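\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,enumerate,hyperref}

\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\init}{in}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Car}{\mathsf{C}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\begin{document}

\title[The sharp Severi inequality]{The sharp Severi inequality for subvarieties of abelian varieties with isolated singularities}
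\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\vol(X)\ge (n+1)!\,\chi(\omega_X)$ when $X$ is a resolution of an $n$-dimensional subvariety of an abelian variety with arbitrary isolated singularities. The constant is optimal. For a singular locus of dimension $s\le n-2$, we prove the same inequality up to the factor $1-(s+1)(s+2)/n^2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper bounds the canonical volume of a subvariety of a complex abelian variety from below in terms of its holomorphic Euler characteristic.

\begin{thm}\label{main}
Let $f\colon X\to A$ be a generically finite morphism from a smooth projective variety of dimension $n\ge2$ to an abelian variety. Assume that $df$ is injective outside finitely many fibers of $f$. Then
$$\vol(X)\ge (n+1)!\,\chi(\omega_X).$$
\end{thm}

Here $\vol(X)$ is the volume of $K_X$, and generically finite means generically finite onto the image. Nothing is assumed about the exceptional fibers. In particular, they may contain divisors which survive on the canonical model. The main case of interest is the following.

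\begin{coro}\label{iso}
Let $X$ be a resolution of a subvariety $Y\subseteq A$ of dimension $n\ge 2$ with isolated singularities. Then $\vol(X)\ge (n+1)!\,\chi(\omega_X)$.
\end{coro}

The constant cannot be improved in any dimension. Indeed, a smooth ample divisor $X$ in an abelian variety of dimension $n+1$ has $\vol(X)=X^{n+1}$ and $\chi(\omega_X)=X^{n+1}/(n+1)!$.

Every variety of maximal Albanese dimension satisfies the Severi inequality $\vol(X)\ge 2\,n!\,\chi(\omega_X)$, by \cite{Par05} for surfaces and by \cite{Bar15, Zha14} in general. Double covers of abelian varieties give equality, so more is expected when the Albanese morphism is birational onto its image. Under this hypothesis Reid conjectured that a minimal surface satisfies $K_X^2\ge6\chi(\omega_X)$, see \cite[Conjecture R.3]{Rei79} and \cite[Question 7.13]{BPS20}. After the partial results of \cite{Cat84, MLP11}, this was recently proved in a stronger form by Du and Ling \cite{DL26}. Their proof uses Noether's formula and resolution of surfaces by normalized blow-ups.

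The example above shows that the $n$-dimensional form of Reid's problem is the inequality $\vol(X)\ge(n+1)!\,\chi(\omega_X)$. For $n\ge 3$, the best general bound known to us for birational Albanese morphisms is $\vol(X)\ge\frac52\,n!\,\chi(\omega_X)$, due to Barja, Pardini and Stoppino \cite{BPS20}. Corollary \ref{iso} solves the problem in every dimension and codimension when the Albanese image has isolated singularities. For such threefolds, for instance, it replaces the constant $15$ by the optimal one, $24$.

We do not obtain the sharp constant for non-isolated singularities. The next theorem comes close to it when the singular locus is small, with a loss which is only quadratic in its dimension.

\begin{thm}\label{gen}
Let $f\colon X\to A$ be a generically finite morphism from a smooth projective variety of dimension $n$ to an abelian variety, and let $0\le s\le n-2$. Assume that $df$ is injective outside the preimage of a closed subset of $A$ of dimension at most $s$. Then
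$$\vol(X)\ge\Big(1-\frac{(s+1)(s+2)}{n^2}\Big)(n+1)!\,\chi(\omega_X).$$
\end{thm}

Theorem \ref{gen} applies to every normal subvariety of an abelian variety, and it is asymptotically sharp when $s=o(n)$. For example, it gives the following.

\begin{coro}\label{small}
Let $X$ be a resolution of an $n$-dimensional subvariety $Y\subseteq A$ whose singular locus has dimension $s\ge0$. If $(s+1)(s+2)<n$, then $\vol(X)\ge n\cdot n!\,\chi(\omega_X)$.
\end{coro}

The proofs begin with the Chen--Jiang decomposition \cite{CJ18}, which makes $f_*\omega_X$ globally generated after an isogeny. We then reduce modulo a large prime $p$ and expand sections of $\omega_X\otimes f^*F_*\cO_A$ in Taylor series in the normal directions. The resulting filtration is an analogue of the canonical filtration of Frobenius direct images studied in \cite{Sun08}. Its graded pieces consist of pluricanonical forms, which may have poles along the contracted divisors. The main point is that they also satisfy vanishing conditions along these divisors, and that on average the conditions compensate for the poles. We prove this with the Cartier operator and Kempf's instability theorem \cite{Kem78}. Sections are counted by means of flags, as in \cite{LM09}.

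\section{Preliminaries}

Varieties are defined over $\C$ until we reduce modulo $p$. We put $q=\dim A$ and $\Omega_0=H^0(A,\Omega_A^1)$, and we use the same symbol for a line bundle on $A$ and its pullback. We write $t_+=\max\{t,0\}$, and $|m|$ for the sum of the entries of a multi-index $m$.

The first part of the next theorem is generic vanishing. The second is a consequence of the Chen--Jiang decomposition.

\begin{thm}[{\cite{GL87, CJ18}, see also \cite{LPS20}}]\label{GV}
Let $f\colon X\to A$ be a generically finite morphism from a smooth projective variety to an abelian variety.
\begin{enumerate}[\rm(i)]
\item For general $\alpha\in\Pic^0(A)$ and all $i>0$, we have $H^i(X,\omega_X\otimes\alpha)=0$.
\item There is an isogeny $\varphi\colon A'\to A$ such that $\varphi^*f_*\omega_X$ is globally generated.
\end{enumerate}
\end{thm}

We use it to choose a convenient model. In the case of Theorem \ref{main} we put $s=0$.

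\begin{lemma}\label{model}
To prove Theorems \ref{main} and \ref{gen}, we may assume that $\chi:=\chi(\omega_X)>0$, that $c:=q-n>0$, and that the following hold.
\begin{enumerate}[\rm(i)]
\item We have $K_X\sim P+Z$, where $Z$ is effective, $P$ is base point free and big, and $f_*\cO_X(P)=f_*\omega_X$.
\item The kernel $N^\vee$ of $\Omega_0\otimes\cO_X\to\Omega_X^1$ is a subbundle. The image of $\bigwedge^n\Omega_0\otimes\cO_X\to\omega_X$ is $\omega_X(-J)\cong\det N$ for an effective divisor $J$.
\item We have $Z\le J$ and $\dim f(\Supp J)\le s$.
\end{enumerate}
\end{lemma}

\begin{proof}
There is nothing to prove if $\chi\le0$. Multiplying $A$ by an elliptic curve, we get $c>0$. Both $\vol(X)$ and $\chi$ are multiplicative in \'etale covers. By Theorem \ref{GV}(ii), we may replace $X$ by a component of a base change and assume that $f_*\omega_X$ is globally generated.

Let $\Sigma\subseteq A$ be a closed set of dimension at most $s$ such that $f$ is unramified over $A\setminus\Sigma$. Then $f$ is finite over $A\setminus\Sigma$, so $|K_X|$ is free outside $f^{-1}(\Sigma)$. The subsystem given by $\bigwedge^n\Omega_0$ is also free there. We make both base ideals invertible by blowing up over $\Sigma$, and we let $Z\le J$ be the fixed parts. The Gauss map is now a morphism, which gives (ii). The global sections of $\omega_X$ generate $f_*\omega_X$ and vanish on $Z$, so $f_*\cO_X(P)=f_*\omega_X$.

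It remains to see that $P$ is big. Since $\chi>0$, semicontinuity gives $H^0(X,\cO_X(P)\otimes\alpha)\ne0$ for every $\alpha$. Take $\alpha$ generating a dense subgroup of $\Pic^0(A)$. It is trivial on a general fiber of the fibration defined by $P$, so $f$ contracts this fiber. As $f$ is generically finite, the fiber is a point.
\end{proof}

We keep this notation from now on. We also put $Q=K_X-J$ and $R=J-Z$. Thus $Q$ is base point free, and
$$P\sim Q+R,\qquad 0\le R\le J,\qquad P^n\le\vol(X).$$

We turn to positive characteristic. Let $k$ be an algebraically closed field of characteristic $p$, let $F$ denote the absolute Frobenius, and put $I=\{0,1,\dots,p-1\}$.

\begin{defi}
The \emph{truncated symmetric algebra} $\bigoplus_\tau T^\tau(V)$ of a vector space or vector bundle $V$ is the quotient of the symmetric algebra of $V$ by the ideal generated by the $p$-th powers of the elements of $V$.
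\end{defi}

If $V$ has basis $y_1,\dots,y_l$, then $T^\tau(V)$ has as a basis the monomials $y^x$ with $x$ in
$$S_\tau=\{x\in I^l\mid |x|=\tau\}.$$

\begin{thm}[{\cite[Theorem 3.4 and Corollary 3.5]{Kem78}}]\label{Kempf}
Let $G$ be a connected semisimple group over $k$, and $v\neq 0$ a vector in a representation of $G$. If $0$ lies in the closure of $Gv$, then the stabilizer of $v$ in $G(k)$ is contained in a proper parabolic subgroup.
\end{thm}

The next lemma is proved in the way Kempf proves the semistability of homogeneous varieties.

\begin{lemma}\label{avg}
Let $\phi\colon I^l\to\Z$ satisfy $\phi(x+x')\le\phi(x)+\phi(x')$ whenever $x,x',x+x'\in I^l$. Let $\overline\phi(\tau)$ be the average of $\phi$ over $S_\tau$. If $\tau_1,\tau_2\ge0$ and $\tau_1+\tau_2\le l(p-1)$, then
$$\overline\phi(\tau_1+\tau_2)\le\overline\phi(\tau_1)+\overline\phi(\tau_2).$$
\end{lemma}

\begin{proof}
Put $\tau_3=\tau_1+\tau_2$ and $V_i=T^{\tau_i}(k^l)$. A $\GL_l$-submodule of $V_i$ is spanned by monomials, and it is stable under the operators $y_j\,\partial/\partial y_{j'}$. These operators connect all the monomials of $V_i$, because the exponents are less than $p$. Hence $V_i$ is irreducible under $\GL_l$, and so under $\SL_l$.

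Multiplication is a nonzero tensor $\mu\in V_1^\vee\otimes V_2^\vee\otimes V_3$. It is fixed by the image of $\SL_l$ in $G=\prod_i\SL(V_i)$, and this image lies in no proper parabolic subgroup. By Theorem \ref{Kempf}, the closure of $G\mu$ does not contain $0$.

Give $y^x\in V_i$ the weight $\phi(x)-\overline\phi(\tau_i)$. After clearing denominators, these weights define a one-parameter subgroup of $G$. Each nonzero component of $\mu$ has weight at most $\overline\phi(\tau_1)+\overline\phi(\tau_2)-\overline\phi(\tau_3)$. So this number cannot be negative.
\end{proof}

Our convention for reduction modulo $p$ is as follows. In each proof we first choose finitely many data over $\C$ and spread them out over a finitely generated $\Z$-algebra. We localize it so that smoothness, transversality, the exact sequences of vector bundles in use, and the properties in Lemma \ref{model} hold on every geometric fiber. We then pass to geometric closed fibers of characteristic $p\to\infty$, without changing the notation. The constants in $O(\cdot)$ may depend on the data chosen over $\C$, but not on $p$. For a variety $W$ over $k$ with a morphism $\psi\colon W\to A$, we put
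$$\cT_W=\psi^*F_*\cO_A.$$
This is a locally free $\cO_W$-algebra of rank $p^q$. The bundle $F_*\cO_A$ is translation invariant, so it is a successive extension of line bundles in $\Pic^0(A)$ by \cite[Theorem 4.17]{Muk78}.

\begin{lemma}\label{red}
Let $L$ be a base point free divisor on $X$ chosen over $\C$. The following hold on the reductions.
\begin{enumerate}[\rm(i)]
\item For general $\alpha\in\Pic^0(A)$, we have $h^0(X,\cT_X(P)\otimes\alpha)=p^q\chi$.
\item Uniformly in $0\le j\le p$ and $\beta\in\Pic^0(A)$, we have $h^i(X,\cO_X(jL)\otimes\beta)=O(p^{n-1})$ for $i>0$, and $h^0(X,\cO_X(jL)\otimes\beta)=j^nL^n/n!+O(p^{n-1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Spreading out one line bundle as in Theorem \ref{GV}(i), we see that the same vanishing holds on a dense open subset of $\Pic^0(A)$ in each reduction. Apply it to the twists of a general $\alpha$ by the factors of $F_*\cO_A$. This gives $h^0(\cT_X\otimes\omega_X\otimes\alpha)=p^q\chi$. Now (i) follows from $f_*\cO_X(P)=f_*\omega_X$ and the projection formula.

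For (ii), choose over $\C$ smooth successive intersections $X=X_0\supseteq X_1\supseteq\cdots$ of members of $|L|$. The numbers $h^i(X_l,\beta)$ are uniformly bounded by semicontinuity, and
$$h^i(X_l,\cO(jL)\otimes\beta)\le h^i(X_l,\beta)+\sum_{j'=1}^{j}h^i(X_{l+1},\cO(j'L)\otimes\beta).$$
By descending induction on $l$, the left side is $O(p^{n-l-i})$ for $1\le i\le n-l$. The estimate for $h^0$ then follows from Riemann--Roch.
\end{proof}

\section{Main results}

We start with the Taylor expansion. Let $\partial_1,\dots,\partial_q$ be a basis of the invariant vector fields on $A$, and $z_1,\dots,z_q$ the dual basis of $\Omega_0$. Let $\psi\colon W\to A$ be a morphism over $k$. The $\partial_i$ act on $\cT_W$ as commuting $\cO_W$-linear derivations. There is a ring homomorphism $\rho\colon\cT_W\to\cO_W$ given by $u\otimes h\mapsto u^p\psi^*h$. By the Leibniz rule,
$$\theta\colon\cT_W\to\cO_W[z_1,\dots,z_q]/(z_1^p,\dots,z_q^p),\qquad\theta(g)=\sum_{m\in I^q}\rho(\partial^mg)\frac{z^m}{m!}$$
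is a ring homomorphism. It satisfies $\theta(ug)=u^p\theta(g)$ for $u\in\cO_W$. Hence it takes sections twisted by a line bundle $M$ to sections twisted by $M^{\otimes p}$. This semilinearity does not affect dimensions, as $k$ is perfect. We write $\init(g)$ for the nonzero homogeneous part of $\theta(g)$ of lowest degree.

\begin{lemma}\label{taylor}
Assume that $W$ is smooth and projective, that $\psi$ is generically unramified, and that the kernel $N_W^\vee$ of $\Omega_0\otimes\cO_W\to\Omega_W^1$ is a subbundle. Then $\theta$ is injective. If $g\ne0$ has order $\tau$ with respect to the ideal $\ker\rho$ at the generic point, then $\init(g)$ is a section of $T^\tau(N_W^\vee)$. In particular, for every line bundle $M$ we have
$$h^0(W,\cT_W\otimes M)\le\sum_\tau h^0(W,T^\tau(N_W^\vee)\otimes M^{\otimes p}).$$
\end{lemma}

\begin{proof}
Let $K=k(W)$ and $l=\dim W$. Choose local coordinates $y_1,\dots,y_q$ on $A$ such that $y_1,\dots,y_l$ restrict to a $p$-basis of $K$. The generic stalk of $\cT_W$ has basis $y^m$, $m\in I^q$, and $\rho$ maps the subalgebra generated by $y_1,\dots,y_l$ isomorphically onto $K$. We identify this subalgebra with $K$ and put $w_j=y_{l+j}-\rho(y_{l+j})$. Then $w_j^p=0$, and the generic stalk is
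$$K[w_1,\dots,w_{q-l}]/(w_1^p,\dots,w_{q-l}^p).$$
The linear parts $\xi_j$ of the $\theta(w_j)$ form a basis of $N_W^\vee$ at the generic point. If $g=\sum u_mw^m$ has order $\tau$, then $\init(g)=\sum_{|m|=\tau}u_m\xi^m\neq0$. Thus $\init(g)$ is a regular section of $T^\tau(\Omega_0)\otimes\cO_W$ which lies generically in the subbundle $T^\tau(N_W^\vee)$. It therefore lies in this subbundle everywhere. Filtering the global sections by $\tau$ gives the inequality.
\end{proof}

We now take $W=X$ and choose the basis $\partial_i$ generally over $\C$. The bundle $N$ has rank $c$ and is generated by the $\partial_i$. Hence $\partial_1,\dots,\partial_{c-1}$ are independent in $N$ outside a set of codimension at least $2$. Moreover, $\partial_1\wedge\dots\wedge\partial_c$ vanishes on a divisor $Q_0\in|Q|$ which has no component in common with $J$.

Let $\theta'$ be obtained from $\theta$ by setting $z_{c+1}=\dots=z_q=0$. The map $N^\vee\to\bigoplus_{i\le c}\cO_Xz_i$ is generically an isomorphism, so $\theta'(g)$ and $\theta(g)$ have the same lowest degree. We order the exponents $b\in I^c$ first by $|b|$, then by $b_c$, and then lexicographically. The \emph{leading term} of $g\neq 0$ is the nonzero term of $\theta'(g)$ with the smallest exponent.

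Let $E$ be a component of $R$. Denote by $\cO_E'$ the local ring of $X$ at the generic point of $E$, by $e$ a uniformizer, and by $R_E\le J_E$ the coefficients of $E$ in $R$ and $J$. Let $\Lambda^0_b\subseteq\cO_E'$ consist of $0$ and of all $\lambda$ such that $\lambda z^b$ is the leading term of an element of $\cT_X\otimes\cO_E'$. This is a module over $(\cO_E')^p$, and so is
$$\Lambda_{b,E}=\Lambda_b^0+e^{pR_E}\cO_E'.$$

\begin{lemma}\label{lattice}
With the notation above, the following hold.
\begin{enumerate}[\rm(i)]
\item If $\lambda z^b$ is the leading term of a local section of $\cT_X$, then $\lambda$ vanishes on the divisor $b_cQ_0$.
\item We have $\Lambda_{b,E}\Lambda_{b',E}\subseteq\Lambda_{b+b',E}$ if $b+b'\in I^c$. The ring $\Lambda_{0,E}$ contains the pullback of the local ring of $A$ along $f(E)$.
\item We have $\Lambda_{b,E}\subseteq\Lambda_{b',E}$ if $b'_i\le b_i$ for all $i$.
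\item With lengths taken over $(\cO_E')^p$, we have
$$\sum_{b\in I^c}\length(\cO_E'/\Lambda_{b,E})\ge\tfrac12(p-1)p^{q-1}R_E.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) At the generic point of a component of $Q_0$, choose a basis $\xi_1,\dots,\xi_c$ of $N^\vee$ such that
$$\xi_j\mapsto z_j+\gamma_jz_c\quad(j<c),\qquad\xi_c\mapsto hz_c,$$
where $h$ is an equation of $Q_0$. By Lemma \ref{taylor}, we can write $\init(g)=\sum u_m\xi^m$ with $u_m$ regular. Let $\ell$ be the least value of $m_c$ which occurs. The part of the image of $\init(g)$ of lowest degree in $z_c$ is $h^\ell\sum_{m_c=\ell}u_mz^m$. Hence $b_c=\ell$, and $h^\ell$ divides $\lambda$.

(ii) This holds because $\theta'$ is a ring homomorphism and the order is compatible with addition.

(iii) Let $g$ have leading term $\lambda z^b$ with $b_i>0$, and put $\tau=|b|$. We claim that $\theta'(\partial_ig)$ and $\partial\theta'(g)/\partial z_i$ agree in degrees less than $\tau$. They can differ only in the coefficients of monomials $z^m$ with $m_i=p-1$. Since $\partial_i^p$ is again an invariant vector field, $\partial^m\partial_i$ is then a product of $|m|-p+2<\tau$ derivations. As $g$ has order $\tau$ with respect to $\ker\rho$, we get $\rho(\partial^m\partial_ig)=0$, which proves the claim. So $\partial_ig$ has leading term $b_i\lambda z^b/z_i$, and (iii) follows by induction.

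(iv) Let $\Car$ be the Cartier operator on forms of top degree, and put $t=(p-1,\dots,p-1)\in I^c$. Choose local coordinates $y_1,\dots,y_q$ on $A$ near the generic point of $f(E)$. Lift $\theta'(y_i)$ to $\tilde y_i\in\cO_E'[z_1,\dots,z_c]$. Then
$$d\tilde y:=d\tilde y_1\wedge\dots\wedge d\tilde y_q\equiv\sigma\wedge dz_1\wedge\dots\wedge dz_c\pmod{(z_1,\dots,z_c)}.$$
Up to sign, $\sigma$ is the pullback to $X$ of the contraction of $dy_1\wedge\dots\wedge dy_q$ with $\partial_1,\dots,\partial_c$. Since $E\not\subseteq Q_0$, we have $\sigma=e^{J_E}\sigma_0$ for a local generator $\sigma_0$ of $\omega_X$.

Let $\lambda\in\Lambda_t^0$. Then $\lambda z^t=\theta'(g)$ for some $g=\sum_{m\in I^q}u_m\otimes y^m$ with $u_m\in\cO_E'$. Thus
$$\tilde g:=\sum u_m^p\tilde y^m\equiv\lambda z^t\pmod{(z_1^p,\dots,z_c^p)}.$$
We have $\Car(\tilde g\,d\tilde y)=u\,d\tilde y$, where $u=u_{(p-1,\dots,p-1)}$. The operator $\Car$ takes multiples of $z_i^p$ to multiples of $z_i$. Setting $z=0$, we obtain $\Car(\lambda\sigma)=u\sigma$. Since $\Lambda_b^0\Lambda_{t-b}^0\subseteq\Lambda_t^0$, the modules $\Lambda_b^0$ and $\Lambda_{t-b}^0$ are orthogonal for the pairing
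$$(h,h')\mapsto\Car(hh'\sigma)/\sigma=\Car(hh'e^{-(p-1)J_E}\sigma_0)/\sigma_0\ \in\ k(X)/\cO_E'.$$
The pairing $\Car(hh'\sigma_0)/\sigma_0$ is perfect on $F_*\cO_E'$. So the displayed pairing is perfect on $\cO_E'/(e^{(p-1)J_E})$, which has length $(p-1)p^{n-1}J_E$. Put $M_b=\cO_E'/(\Lambda_b^0+e^{pJ_E}\cO_E')$. It follows that
$$\length M_b+\length M_{t-b}\ge(p-1)p^{n-1}J_E.$$
The module $M_b$ is killed by the $J_E$-th power of the uniformizer $e^p$ of $(\cO_E')^p$. Writing it as a sum of cyclic modules, we find
$$\length(\cO_E'/\Lambda_{b,E})=\length(M_b/e^{pR_E}M_b)\ge\frac{R_E}{J_E}\length M_b.$$
Summing over the $p^c$ values of $b$ gives (iv).
\end{proof}

Next we convert Lemma \ref{lattice}(iv) into vanishing on a curve. Assume that $s=0$, so that $f$ contracts each component of $R$ to a point. Fix a very ample divisor $H$ on $A$ which avoids these points and does not contain $f(X)$. Fix an integer $j>0$, and put
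$$D=P+jH,\qquad d=D^n,\qquad r=R\cdot D^{n-1}=R\cdot P^{n-1}.$$
Choose general $D_1,\dots,D_{n-1}\in|D|$ over $\C$. Their successive intersections are smooth and irreducible. The curve $C=D_1\cap\dots\cap D_{n-1}$ meets $\Supp R$ transversally, at smooth points of $\Supp R$ outside $Q_0$.

Since $f_*\cO_X(D)$ is globally generated, a general member of $|D|$ through a general point contains no other point of the same fiber of $f$. Hence $f|_C$ is birational onto its image. For each $x\in C\cap\Supp R$, we can therefore choose two functions in the maximal ideal of $\cO_{A,f(x)}$ whose restrictions to $C$ have coprime orders at $x$. We include them in the data to be spread out. Thus there is a constant $c_0$, independent of $p$, such that every integer $\ge c_0$ is the order on $C$ at $x$ of a function in $\cO_{A,f(x)}$.

Taking successive orders of vanishing along $D_1$, $D_1\cap D_2$, and so on, assigns to a nonzero local section $\lambda$ an exponent $\nu(\lambda)\in\N^{n-1}$ and a leading coefficient $\overline\lambda$ on $C$. For $a\in\N^{n-1}$, $b\in I^c$ and $x\in C\cap E$, put
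$$u_{b,x}(a)=\min\{\ord_x\overline\lambda\mid 0\ne\lambda\in\Lambda_{b,E}\cap\cO_{X,x},\ \nu(\lambda)=a\}.$$
Let $u_b(a)$ be the sum of these numbers over all $x\in C\cap\Supp R$. Since $e^{pR_E}\cO_E'\subseteq\Lambda_{b,E}$, we have $0\le u_b(a)\le pr$.

\begin{lemma}\label{gain}
We have
$$\sum_{b\in I^c}\ \sum_{|a|+b_c\le p}u_b(a)\ge\frac{p^qr}{(n+1)!}-O(p^{q-1}).$$
\end{lemma}

\begin{proof}
We first bound the sum over $a\in I^{n-1}$. Fix $x\in C\cap E$, let $v_i$ be a local equation of $D_i$, and put
$$\Lambda=\Lambda_{b,E}\cap\cO_{X,x},\qquad\mathfrak v=(v_1^p,\dots,v_{n-1}^p).$$
The $\cO_{X,x}^p$-module $\cO_{X,x}/\Lambda$ is supported on $E$, and its localization at the generic point of $E$ is $\cO_E'/\Lambda_{b,E}$. The $v_i$ restrict to a regular system of parameters on $E$. The length of the quotient of a module by a system of parameters is at least the corresponding multiplicity. Hence
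$$\dim_k\cO_{X,x}/(\Lambda+\mathfrak v)\ge\length(\cO_E'/\Lambda_{b,E}).$$

The ring $\cO_{X,x}/\mathfrak v$ has a lexicographic filtration with one graded piece $v^a\cO_{C,x}$ for each $a\in I^{n-1}$. The leading coefficients of the elements of $\Lambda$ of exponent $a$, together with $0$, form an $\cO_{A,f(x)}$-submodule of $\cO_{C,x}$ by Lemma \ref{lattice}(ii). It contains a power of the maximal ideal, and it contains elements of every order $\ge u_{b,x}(a)+c_0$. Its codimension is therefore at most $u_{b,x}(a)+c_0$. This gives
$$\sum_{a\in I^{n-1}}(u_{b,x}(a)+c_0)\ge\length(\cO_E'/\Lambda_{b,E}).$$
Summing over $x$ and $b$ and applying Lemma \ref{lattice}(iv), we get
\begin{equation}\label{cube}
\sum_{b\in I^c}\ \sum_{a\in I^{n-1}}u_b(a)\ge\tfrac12p^qr-O(p^{q-1}).
\end{equation}

We now pass from the cube to the simplex. Fix $b'\in I^{c-1}$, and define a function on $I^{n+1}=I\times I^{n-1}\times I$ by
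$$\phi(x_0,a,\ell)=u_{(b',\ell)}(a).$$
If $\ell+\ell'<p$, then Lemma \ref{lattice}(ii) and (iii) give
$$\Lambda_{(b',\ell),E}\,\Lambda_{(b',\ell'),E}\subseteq\Lambda_{(b',\ell),E}\,\Lambda_{(0,\ell'),E}\subseteq\Lambda_{(b',\ell+\ell'),E}.$$
So $\phi$ is subadditive. By Lemma \ref{avg}, we have $\overline\phi(ip)\le i\,\overline\phi(p)$ for all $i\ge1$ with $S_{ip}\neq\emptyset$.

For each $(a,\ell)\in I^n$ there is a unique $x_0\in I$ such that $x_0+|a|+\ell=ip$ for some integer $i$. This identifies $I^n$ with the disjoint union of the sets $S_{ip}$. As $(a,\ell)$ runs through $I^n$, each of the $n+1$ coordinates is uniformly distributed in $I$. So the average of $i$ is $(n+1)(p-1)/2p\le(n+1)/2$. Treating the single point of $S_0$ separately, we obtain
$$\sum_{(a,\ell)\in I^n}u_{(b',\ell)}(a)\le\frac{n+1}{2}\,p^n\,\overline\phi(p)+pr.$$
By \eqref{cube}, the sum of $\overline\phi(p)$ over all $b'$ is at least $p^cr/(n+1)-O(p^{c-1})$. The set $S_p$ has $p^n/n!+O(p^{n-1})$ points, and they all satisfy $|a|+\ell\le p$. The lemma follows.
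\end{proof}

We can now prove the sharp inequality.

\begin{proof}[Proof of Theorem \ref{main}]
Choose $j$ so large that $d>r$, and reduce modulo $p$. Let $\alpha\in\Pic^0(A)$ be general. For $b\in I^c$, let
$$\cA_b\subseteq\cO_X(pP-b_cQ_0)\otimes\alpha^{\otimes p}$$
be the sheaf of sections whose germ at the generic point of each component $E$ of $R$ lies in $\Lambda_{b,E}\,\eta^p$. Here $\eta$ is a local generator of $\cO_X(P)\otimes\alpha$, and the condition does not depend on its choice. Filter $H^0(X,\cT_X(P)\otimes\alpha)$ by leading terms. By Lemmas \ref{red}(i) and \ref{lattice}(i), we have
\begin{equation}\label{start}
p^q\chi\le\sum_bh^0(\cA_b).
\end{equation}
By the definition of $\Lambda_{b,E}$, the sheaf $\cA_b$ contains the line bundle
$$\cH_b=\cO_X(pP-b_cQ_0-pR)\otimes\alpha^{\otimes p}\cong\cO_X((p-b_c)Q)\otimes\alpha^{\otimes p}.$$

Let $\cH_b^+\subseteq\cA_b^+$ be obtained from $\cH_b\subseteq\cA_b$ by allowing poles along $(p-b_c)jH$. Since $H$ is disjoint from $\Supp R$, we have $\cA_b^+/\cH_b^+\cong\cA_b/\cH_b$. The two cohomology sequences give
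$$h^0(\cA_b)\le h^0(\cH_b)+h^0(\cA_b/\cH_b)\le h^0(\cH_b)+h^0(\cA_b^+)-h^0(\cH_b^+)+h^1(\cH_b^+).$$
Apply Lemma \ref{red}(ii) to $Q$ and $Q+jH$, and sum over $b$. With \eqref{start}, this yields
\begin{equation}\label{twist}
p^q\chi\le\sum_bh^0(\cA_b^+)+\frac{p^q}{(n+1)!}\big(Q^n-(Q+jH)^n\big)+O(p^{q-1}).
\end{equation}

The sheaf $\cA_b^+$ is contained in a line bundle numerically equivalent to $(p-b_c)D+b_cR$. We filter its sections by $\nu$, and put $y=p-b_c-|a|$. The leading coefficients of exponent $a$ are sections of a line bundle of degree $yd+b_cr$ on $C$, and they vanish on a divisor of degree $u_b(a)$. Therefore
$$h^0(\cA_b^+)\le\sum_{a\in\N^{n-1}}\big(yd+b_cr-u_b(a)+1\big)_+.$$
Recall that $|b_cr-u_b(a)|\le pr$. If $|y|>(pr+1)/d$, the summand equals $yd+b_cr-u_b(a)+1$ for $y\ge0$, and it equals $0$ for $y<0$. If $|y|\le(pr+1)/d$, the summand exceeds the value given by this rule by at most $pr+1$. The number of pairs $(a,b)$ in the second range is at most $2^{n-1}p^{q-1}r/d+O(p^{q-2})$. Hence
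$$\sum_bh^0(\cA_b^+)\le\sum_b\ \sum_{|a|+b_c\le p}\big(yd+b_cr-u_b(a)\big)+\frac{2^{n-1}r^2}{d}p^q+O(p^{q-1}).$$
Over the range of the double sum, both $\sum y$ and $\sum b_c$ equal $p^q/(n+1)!+O(p^{q-1})$. By Lemma \ref{gain}, the terms $u_b(a)$ compensate for the terms $b_cr$. We conclude that
$$\sum_bh^0(\cA_b^+)\le p^q\Big(\frac{d}{(n+1)!}+\frac{2^{n-1}r^2}{d}\Big)+O(p^{q-1}).$$

Substitute this in \eqref{twist}, divide by $p^q$, and let $p\to\infty$. We get
$$(n+1)!\,\chi\le(P+jH)^n-(Q+jH)^n+Q^n+(n+1)!\,\frac{2^{n-1}r^2}{d}.$$
Since $P-Q\sim R$ and $H$ is trivial on $\Supp R$, we have
$$(P+jH)^n-(Q+jH)^n=\sum_{i=0}^{n-1}R\cdot P^i\cdot Q^{n-1-i}=P^n-Q^n.$$
Finally, let $j\to\infty$. Then $d\to\infty$ while $r$ stays fixed, so $(n+1)!\,\chi\le P^n\le\vol(X)$.
\end{proof}

For Theorem \ref{gen} we need one more estimate, which is proved over $\C$.

\begin{lemma}\label{kappa}
In the situation of Lemma \ref{model} with $0\le s\le n-2$, we have
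$$Q\cdot P^{n-1}\ge\Big(1-\frac{s+1}{n}\Big)P^n.$$
\end{lemma}

\begin{proof}
Let $H$ be very ample on $A$, and let $W\subseteq X$ be the intersection of the pullbacks of $s+1$ general members of $|H|$. It is smooth and irreducible, and it is disjoint from $R$. Extend the successive intersections to a full admissible flag on $X$. We use the associated Okounkov bodies $\Delta(\cdot)$, whose Euclidean volume for an ample class $L$ on $X$ is $L^n/n!$ by \cite[Theorem A]{LM09}.

Let $B$ be ample on $X$, and put $P'=P+\varepsilon B$ and $Q'=Q+\varepsilon B$ for a rational $\varepsilon>0$. Let $\Delta_W$ be the Okounkov body of $P'|_W\sim_{\mathbb Q}Q'|_W$. Serre vanishing gives $\{0\}\times\Delta_W\subseteq\Delta(Q')$. The leading coefficient on $W$ of a section of $mP'$ is a section of $(mP'-iH)|_W$ for some $i\ge0$. Since $H$ is base point free, the slice $\Delta_a$ of $\Delta(P')$ over any $a\in\R^{s+1}$ is contained in $\Delta_W$. For rational $\delta>0$, the slice of $\Delta(P'+\delta Q')$ over $a$ thus contains $\Delta_a+\delta\Delta_W\supseteq(1+\delta)\Delta_a$. It follows that
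$$(P'+\delta Q')^n\ge(1+\delta)^{n-s-1}P'^n.$$
Compare the derivatives at $\delta=0$, and let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gen}]
We now let $C$ be the intersection of $n-1$ general members of $|P|$. Put $d=P^n$ and $\kappa=(Q\cdot C)/d$. By Lemma \ref{kappa}, we have $1-\beta\le\kappa\le1$, where $\beta=(s+1)/n<1$.

We first bound the degree $\iota$ of the zero divisor of $d(f|_C)$. This divisor is supported on $C\cap\Supp J$. Let $E$ be a component of $J$, and $m$ the order along $E$ of the ideal of $f(E)$. Each point of $C\cap E$ is a general point of $E$, and the intersection is transversal. Hence $d(f|_C)$ vanishes there to order at most $m-1$. Near a general point of $f(E)$, choose coordinates on $A$ of which all but at most $s$ vanish on $f(E)$. A wedge product of $n$ of their differentials has at least $n-s$ factors vanishing to order at least $m-1$ along $E$. So $J_E\ge(n-s)(m-1)$, and
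$$\iota\le\frac{J\cdot C}{n-s}.$$

Let $N_C$ be the bundle of rank $q-1$ attached to $f|_C$ as in Lemma \ref{taylor}. There is an exact sequence
$$0\to N'\to N_C\to N|_C\to0.$$
We have $\deg N_C=\deg K_C-\iota$, so adjunction gives $\deg N'=(n-1)d+J\cdot C-\iota$. The differential of $f$ induces a map $N_{C/X}=\cO_C(P)^{\oplus(n-1)}\to N'$ which is generically an isomorphism. Saturating the images of a coordinate flag, we filter $N'$ by line bundles of degrees $\mu_1,\dots,\mu_{n-1}\ge d$. Since $J\cdot C\ge R\cdot C=(1-\kappa)d$, they satisfy
$$\sum_{i=1}^{n-1}(\mu_i-d)=J\cdot C-\iota\ge\gamma(1-\kappa)d,\qquad\text{where }\gamma=1-\frac1{n-s}.$$
The globally generated bundle $N|_C$ has a trivial subbundle of rank $c-1$, with quotient of degree $\mu_n=\kappa d$. Therefore
\begin{equation}\label{prod}
\mu_1\cdots\mu_n\ge d^n\kappa\big(1+\gamma(1-\kappa)\big).
\end{equation}

For general $\alpha\in\Pic^0(A)$, we have $H^{i-1}(X,\cO_X((1-i)P)\otimes\alpha)=0$ for $1\le i\le n-1$. This is clear for $i=1$, and it is Kawamata--Viehweg vanishing for $i>1$. The Koszul complex then gives $H^0(X,\mathcal I_C(P)\otimes\alpha)=0$.

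We reduce modulo $p$. The last vanishing still holds for general $\alpha$. Applying it to the factors of $F_*\cO_A$, we see that the sections of $\cT_X(P)\otimes\alpha$ restrict injectively to $C$. The filtration of $N_C$ induces a filtration of $\bigoplus_\tau T^\tau(N_C^\vee)$ by line bundles indexed by $I^{q-1}$. Lemmas \ref{red}(i) and \ref{taylor} now give
$$p^q\chi\le h^0(C,\cT_C(P)\otimes\alpha)\le p^{c-1}\sum_{m\in I^n}\Big(pd-\sum_{i=1}^nm_i\mu_i+1\Big)_+.$$
Dividing by $p^q$ and letting $p\to\infty$, we find
$$\chi\le\int_{\R_{\ge0}^n}\Big(d-\sum_{i=1}^nt_i\mu_i\Big)_+dt=\frac{d^{n+1}}{(n+1)!\,\mu_1\cdots\mu_n}.$$
By \eqref{prod}, we get $\vol(X)\ge d\ge\kappa(1+\gamma(1-\kappa))(n+1)!\,\chi$. The function $\kappa(1+\gamma(1-\kappa))$ is increasing on $[0,1]$. Its value is therefore at least
$$(1-\beta)(1+\gamma\beta)=1-\beta^2-\frac{\beta(1-\beta)}{n-s}\ge1-\beta^2-\frac\beta n=1-\frac{(s+1)(s+2)}{n^2}.$$
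This proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{iso}]
Both sides are birational invariants, so we may assume that $X\to Y$ is an isomorphism over the smooth locus. Then Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{small}]
Choose $X$ in the same way. The hypothesis implies that $s\le n-2$, and the constant in Theorem \ref{gen} is at least
$$\Big(1-\frac{n-1}{n^2}\Big)(n+1)!=\frac{n^3+1}{n^2}\,n!,$$
which is greater than $n\cdot n!$.
\end{proof}

\end{document}
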